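\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sn}{\mathbb{S}^n}
\newcommand{\eps}{\varepsilon}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Breakdown of the fractional Yamabe flow]{Singularities of the fractional Yamabe flow and nonexistence for the fractional Yamabe problem: the case of orders greater than two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The fractional Yamabe problem and its flow are defined for every $\gamma\in(0,n/2)$. We show that both break down for $\gamma>1$. First, on any compact manifold, the flow becomes singular in an arbitrarily short time for a set of smooth initial metrics which is open and dense in the energy topology. Second, for every $n\ge3$ and every non-integer $\gamma\in(1,n/2)$, we construct Poincar\'e-Einstein metrics on the ball whose conformal infinity contains no metric of constant fractional curvature. They are arbitrarily close to the hyperbolic metric, their conformal infinities have positive Yamabe constant, and on them every solution of the flow becomes singular in finite time. The construction rests on a homogenization theorem for the scattering operator.
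\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Every conformal class on a closed manifold of dimension $n\ge3$ contains a metric of constant scalar curvature. Hamilton proposed to find it by means of the evolution
$$\partial_tg=-(R_g-r_g)g,$$
where $r_g$ is the mean value of the scalar curvature $R_g$. This flow stays smooth for all times; for its convergence see \cite{Ye,Br1,Br2}. Graham and Zworski \cite{GZ} placed the conformal Laplacian in a family of conformally covariant operators $P^g_\gamma$ of order $2\gamma$, $0<\gamma<n/2$, acting on the conformal infinity $M$ of a Poincar\'e-Einstein manifold. The function $Q^g_\gamma=P^g_\gamma(1)$ is the fractional curvature \cite{CG}. The fractional Yamabe problem asks for a conformal metric for which it is constant.

\subsection{The flow of order $2\gamma$}
Following work of Jin and Xiong \cite{JX} on the sphere, Daskalopoulos, Sire and V\'azquez \cite{DSV} posed, for all $\gamma\in(0,n/2)$, the evolution problem
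\begin{equation}\label{flow}
\partial_tg=-\big(Q^g_\gamma-q^g_\gamma\big)g,\qquad g(0)\in[g_0],
\end{equation}
where $q^g_\gamma$ is the mean value of $Q_\gamma^g$. (We omit a factor which depends only on the conserved volume.)

For $\gamma<1$ there is an extensive theory: see \cite{GQ,KMW,MN} for the stationary problem and \cite{JX,DSV,CSS,ACH} for the flow. For $\gamma>1$, constant curvature metrics have been found under hypotheses which give a positive Green function. This was done in \cite{QR} for a class of locally conformally flat manifolds, and in \cite{GM,HY,MV,MaN} for integer $\gamma$. A maximum principle for $1<\gamma<2$ is proved in \cite{CC}. For $\gamma=2$ a different, nonlocal flow is studied in \cite{GM,GLW}. The behavior of \eqref{flow} itself for $\gamma>1$ is left as an open problem in \cite{CSS}.

\subsection{The two problems and the results}
We address two questions in the range $\gamma>1$. Does the flow stay smooth? Is there always a constant curvature metric to which it could converge? Both have a negative answer.

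\begin{theorem}\label{T1}
Let $1<\gamma<n/2$, let $(M^n,g_0)$ be a closed manifold on which $P^{g_0}_\gamma$ is defined, and let $T>0$. Among the smooth positive functions on $M$ there is a set $\mathcal U_T$, open for the $L^{2n/(n-2\gamma)}$ norm and dense for the $H^\gamma$ norm, with the following property. If $u_0\in\mathcal U_T$, then \eqref{flow} has no smooth solution on $[0,T]$ with $g(0)=u_0^{4/(n-2\gamma)}g_0$.
\end{theorem}

Our main result is the following.

\begin{theorem}\label{T2}
Let $n\ge3$ and let $\gamma\in(1,n/2)$ be a non-integer. There is a sequence of Poincar\'e-Einstein metrics $g_j^+$ on the $(n+1)$-dimensional ball, with smooth conformal infinities $(\Sn,[g_j])$, such that:
\begin{enumerate}
\item[(a)] no metric in $[g_j]$ has constant $Q_\gamma$-curvature;
\item[(b)] there is no initial metric in $[g_j]$ for which \eqref{flow} has a smooth solution on $[0,\infty)$;
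\item[(c)] some metric in $[g_j]$ has $Q_\gamma<0$ everywhere;
\item[(d)] the bottom of the spectrum of $-\Delta_{g_j^+}$ is $n^2/4$. As $j\to\infty$, the sectional curvatures of $g_j^+$ tend uniformly to $-1$, the metrics $g_j$ tend to the round metric in $C^\beta$ for every $\beta<\gamma$, and $R_{g_j}\to n(n-1)$ uniformly.
\end{enumerate}
\end{theorem}

Some comments are in order.

\smallskip
\noindent(i) The threshold $\gamma=1$ is sharp. For $\gamma\le1$ the flow on the round sphere is global for all smooth data \cite{Ye,JX}. For $\gamma<1$ and a smoothly compactifiable Poincar\'e-Einstein manifold of positive Yamabe type, other than hyperbolic space, the inequality of Wang and Zhou \cite{WZ} verifies the existence criterion of \cite{GQ}.

\noindent(ii) The closest earlier result that we know of concerns the Paneitz operator, $\gamma=2$. Hang \cite{Ha} reports an example (reference [Z] there) of a conformal class with negative Yamabe constant in which $Q$ cannot be made positive, negative or identically zero. By (c) and (d), our obstruction is of another kind. Moreover, for non-integer $\gamma$ the operator depends on the whole Einstein filling, so the filling has to be constructed and controlled as well.

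\noindent(iii) Theorem \ref{T1} includes integer $\gamma$. It applies to the round sphere, with initial energy arbitrarily close to the minimum. We make no claim about initial metrics with $Q_\gamma\ge0$, nor about solvability when $P_\gamma$ is a positive operator.

\subsection{The fast diffusion formulation and the method}
Put $p=\frac{n+2\gamma}{n-2\gamma}$, $P=P^{g_0}_\gamma$ and $g=u^{4/(n-2\gamma)}g_0$. Then $Q^g_\gamma=u^{-p}Pu$. After multiplying time by a constant, \eqref{flow} becomes
\begin{equation}\label{norm}
\partial_tu^p=-Pu+q\,u^p,\qquad q=\frac{\la Pu,u\ra}{\int u^{p+1}} .
\end{equation}
If $\mu'=-q\mu/p$ and $\mu(0)=1$, then in the time variable $\int_0^t\mu^{p-1}$ the function $\mu u$ solves
\begin{equation}\label{unnorm}
\partial_tu^p=-Pu .
\end{equation}

Both theorems come from comparing $u$ with a function $\psi$ which has a shallow negative well, $\psi\approx|x|^2-\alpha$. Staying nonnegative in the well costs energy at least of order $\alpha^{2-\gamma+n/2}$, while the possible gain is of order $\alpha^{1+n/2}$. The cost is the larger exactly when $\gamma>1$. This is related to the behavior of truncations found by Musina and Nazarov \cite{MuN}. In Section \ref{S3} we insert this observation in a relative entropy argument, in the spirit of \cite{Da}. In Section \ref{S4} it yields a potential $V\ge0$ on the sphere for which $(P-V)u=\lambda u^p$ has no positive solution.

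In Sections \ref{S5} and \ref{S6} we show that $P-V$ can be approximated by scattering operators of Einstein metrics. These metrics carry a wave of length $\eps$ and amplitude $\eps^\gamma$ near the boundary. The idea is borrowed from the back-reaction of high-frequency gravitational waves \cite{CB,Bu} and from the extra potential which appears in the homogenization problem of \cite{CM}. The helical ansatz is familiar in holography \cite{DGP}.

\section{Conformal fractional Laplacians and Einstein metrics}\label{S2}

\subsection{The scattering operator}
A conformally compact metric $g^+$ in dimension $n+1$ is Poincar\'e-Einstein if $\Ric(g^+)=-ng^+$. Suppose it is $C^2$ conformally compact and has a smooth conformal infinity $[g_0]$. By \cite{CDLS}, after a $C^{1,1/2}$ change of collar coordinates which fixes the boundary,
\begin{equation}\label{nf}
g^+=y^{-2}(dy^2+G_y),\qquad G_0=g_0,
\end{equation}
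where $G_y$ is smooth or polyhomogeneous, and even in $y$ below order $n$.

The following facts hold for such metrics \eqref{nf}, Einstein or not (see \cite{GZ}, and \cite{Ma,GuQ} for the polyhomogeneous setting). Let $\gamma\in(0,n/2)$ be a non-integer, and put
$$s=\frac n2+\gamma,\qquad m=\lfloor\gamma\rfloor,\qquad \LL_{g^+}=-\Delta_{g^+}-s(n-s).$$
Assume that $\LL_{g^+}$ has no $L^2$ kernel. Each $f\in C^\infty(M)$ has a unique \emph{Poisson extension}, that is, a solution of $\LL_{g^+}u=0$ with
\begin{equation}\label{exp}
u=y^{n-s}\big(f+y^2f_1+\dots+y^{2m}f_m\big)+y^sf_*+o(y^s).
\end{equation}
One sets $P^{g_0}_\gamma f=d_\gamma f_*$, where $d_\gamma=2^{2\gamma}\Gamma(\gamma)/\Gamma(-\gamma)$. For integer $\gamma$ one takes the GJMS operator. In both cases $P=P_\gamma^{g_0}$ is a conformally covariant, self-adjoint pseudodifferential operator with principal symbol $|\xi|^{2\gamma}$. The G\aa rding and Sobolev inequalities read
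\begin{equation}\label{gard}
\la Pf,f\ra\ge c\|f\|^2_{H^\gamma}-C\|f\|_2^2,\qquad \|f\|_{p+1}\le C\|f\|_{H^\gamma}.
\end{equation}

\subsection{The Einstein equation in normal form}
Let $g^+=r^{-2}(dr^2+G_r)$ and $S=\frac12G^{-1}G'$, where a prime denotes $\partial_r$. Up to signs, the components of $\Ric(g^+)+ng^+$ in an orthonormal frame are
\begin{equation}\label{ein}
\begin{split}
\EE^{\rm tan}&=r^2\Big(S'+(\tr S)S-\frac{n-1}rS-\frac{\tr S}rI-\Ric(G_r)\Big),\\
\EE^{\rm nor}&=r^2\Big(\tr S'-\frac{\tr S}r+\tr S^2\Big),\qquad
\EE^{\rm mix}=r^2\big(\operatorname{div}S-d\tr S\big).
\end{split}
\end{equation}
For each $G_0$ there is an even polynomial $G_r$ of degree less than $n$ for which all three are $O(r^n)$. Its coefficients are determined recursively by $\EE^{\rm tan}$ alone \cite{FG}.

\subsection{Hyperbolic space}
We identify the ball with the half-space $\{(x,y):x\in\RR^n,\ y>0\}$, and write
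$$g_{\mathbb H}=\frac{dy^2+|dx|^2}{y^2},\qquad \rho=\frac{2y}{1+|x|^2+y^2},\qquad J=\frac2{1+|x|^2}.$$
Then $\rho\le1$ is a smooth defining function on the closed ball, it induces the round metric $J^2|dx|^2$, and
\begin{equation}\label{rho}
-\Delta_{g_{\mathbb H}}\rho^\nu=\nu(n-\nu)\rho^\nu+\nu(\nu+1)\rho^{\nu+2}.
\end{equation}
A function $f$ on $\Sn$ corresponds to $f^\flat=J^{n-s}f$ on $\RR^n$, and $Pf=J^{-s}(-\Delta)^\gamma f^\flat$. The Poisson kernel is a multiple of $y^s(y^2+|x|^2)^{-s}$. On spherical harmonics of degree $j$ the operator $P$ has the eigenvalue $\lambda_j=\Gamma(j+s)/\Gamma(j+n-s)>0$. In particular $\lambda_1=p\lambda_0$.

For $\nu>0$ let $\varphi_\nu(r)=2^{1-\nu}\Gamma(\nu)^{-1}r^\nu K_\nu(r)$, where $K_\nu$ is the modified Bessel function. This is the exponentially decaying solution of
$$\varphi_\nu''+\frac{1-2\nu}r\varphi_\nu'=\varphi_\nu,\qquad\varphi_\nu(0)=1 .$$
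Its expansion at $0$ is even below order $2\nu$. The coefficient of $r^{2\gamma}$ in $\varphi_\gamma$ is $1/d_\gamma$.

\section{Singularities on general compact manifolds}\label{S3}

Fix a smooth function $f>0$ on $M$. We construct singular initial data near $f$.

\smallskip
\noindent{\sc A comparison function.}
The Taylor coefficients in $t$ of a solution of \eqref{unnorm} are determined recursively by its initial value. So there is a polynomial $F(t)$, with coefficients in $C^\infty(M)$, such that
$$F(0)=f,\qquad \partial_tF^p+PF=O(t^n).$$
Take normal coordinates at a point $x_0$. Let $\zeta\ge0$ be smooth and compactly supported in the unit ball, with $\zeta=1-|x|^2$ near $0$ and $\zeta<1$ away from $0$. For $0<\ell\ll\alpha\ll1$ and $0\le t\le\ell^{2\gamma}$, put
$$Z=(1+\alpha)f(x_0)\,\zeta(x/\ell),\qquad \psi(t)=F(t)-Z .$$
In this section $c$ and $C$ do not depend on the small parameters.

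On the ball $B_\ell$ we have $F=f(x_0)+O(\ell)$. Hence $\psi_-=\max(-\psi,0)$ is at most $C\alpha$, is supported in $|x|\le C\alpha^{1/2}\ell$, and is at least $c\alpha$ for $|x|\le c\alpha^{1/2}\ell$. It follows that
\begin{equation}\label{well}
\|\psi_-\|_1\le C\alpha^{1+n/2}\ell^n,\qquad \|\psi_-\|^2_{p+1}\ge c\,\alpha^{2-\gamma+n/2}\ell^{n-2\gamma}.
\end{equation}
Since $P$ has order $2\gamma$,
\begin{equation}\label{PZ}
\|PZ\|_\infty\le C\ell^{-2\gamma},\qquad\|PZ\|_2\le C\ell^{n/2-2\gamma}.
\end{equation}

\smallskip
\noindent{\sc Relative entropy.}
For $u\ge0$ and $\psi\in\RR$ let
$$e(u,\psi)=\frac p{p+1}u^{p+1}-u^p\psi+\frac1{p+1}\psi_+^{p+1}.$$
Then $e(\psi_+,\psi)=0$ and
\begin{equation}\label{elow}
e(u,\psi)\ge\int_{\psi_+}^up\,\tau^{p-1}(\tau-\psi_+)\,d\tau\ge c\,(u-\psi_+)^2(u+\psi_+)^{p-1}.
\end{equation}

\begin{lemma}\label{Lent}
There are $\alpha,\eta>0$ such that the following holds for all small $\ell$. Let $u$ be a smooth positive solution of \eqref{unnorm} on $[0,t_1]$, and let $D(t)=\int_Me(u,\psi)$. If $D(0)<\eta\ell^n$, then $t_1<\ell^{2\gamma}$ and $D<\eta\ell^n$ on $[0,t_1]$.
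\end{lemma}

\begin{proof}
We have $D'=-\la Pu,u-\psi\ra+\int(\psi_+^p-u^p)F_t$. Writing $u=(u-\psi)+F-Z$, we get
$$D'=-\la P(u-\psi),u-\psi\ra+\la PZ,u-\psi\ra+R,$$
where
$$R=\int_MF_t\big[pF^{p-1}(u-\psi)-(u^p-\psi_+^p)\big]+O(\ell^n)\|u-\psi\|_1 .$$
Consider a time $t\le\ell^{2\gamma}$ at which $D\le\eta\ell^n$, with $\eta\le1$. Outside $B_\ell$ we have $\psi=F\ge c$, and the bracket is bounded by $Ce(u,\psi)$. Inside $B_\ell$ it is bounded by $C(1+e(u,\psi))$. Thus $|R|\le C\ell^n$. From \eqref{elow}, with H\"older's inequality on $B_\ell$,
$$\|u-\psi_+\|_2\le C\eta^{1/(p+1)}\ell^{n/2},\qquad\|u-\psi\|_2^2\le C\ell^n .$$
Since $u>0$, we have $|u-\psi|\ge\psi_-$, and \eqref{gard} gives
$$\la P(u-\psi),u-\psi\ra\ge c\|\psi_-\|_{p+1}^2-C\ell^n.$$
In the term with $PZ$ we write $u-\psi=(u-\psi_+)+\psi_-$ and use \eqref{PZ}. With \eqref{well}, this yields
$$D'\le\ell^{n-2\gamma}\big(-c\,\alpha^{2-\gamma+n/2}+C\alpha^{1+n/2}+C\eta^{1/(p+1)}+C\ell^{2\gamma}\big).$$
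As $\gamma>1$, we can fix $\alpha$ so that the first two terms have a negative sum $-2\kappa$. We then fix $\eta<\kappa$ small, and take $\ell$ small, so that $D'\le-\kappa\ell^{n-2\gamma}$. Hence $D$ decreases, and it would be negative at $t=\ell^{2\gamma}$. Since $D\ge0$, the solution cannot reach that time.
\end{proof}

\subsection*{Proof of Theorem \ref{T1}}
Let $\mathcal U_{f,\ell}$ be the set of smooth $u_0>0$ with $\int e(u_0,\psi(0))<\eta\ell^n$. It is open for the $L^{p+1}$ norm. Suppose that \eqref{norm} has a smooth positive solution $u$ on $[0,T']$ starting in this set. We apply Lemma \ref{Lent} to $\mu u$. By \eqref{elow}, the norm $\|\mu u\|_{p+1}=\mu\|u_0\|_{p+1}$ stays close to $\|f\|_{p+1}$, so $\mu\ge1/2$. The lemma gives $\int_0^{T'}\mu^{p-1}<\ell^{2\gamma}$, whence $T'<2^{p-1}\ell^{2\gamma}$.

Next choose a smooth $\tilde\zeta<1$, compactly supported in the unit ball and uniformly close to $\min\{(1+\alpha)\zeta,1\}$. Put $u_0=f-f(x_0)\tilde\zeta(x/\ell)$. For small $\ell$ this function is positive, equals $\psi(0)$ outside $B_\ell$, and is as close to $\psi_+(0)$ on $B_\ell$ as we wish. So, with $\tilde\zeta$ fixed, $u_0\in\mathcal U_{f,\ell}$ for all small $\ell$. Moreover $\|u_0-f\|_{H^\gamma}=O(\ell^{n/2-\gamma})\to0$.

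It remains to let $\mathcal U_T$ be the union of the sets $\mathcal U_{f,\ell}$, over all $f$ and all $\ell$ small in terms of $f$ and $T$. \qed

\section{An elliptic obstruction}\label{S4}

From now on $\gamma\in(1,n/2)$ is not an integer, and $P$ is the operator of the round sphere. Norms refer to the round metric. Note that $\|f\|=\la Pf,f\ra^{1/2}$ is equivalent to the $H^\gamma$ norm. We consider operators $L=P^g_\gamma-V$ on $\Sn$, with $V$ continuous. They are symmetric with respect to $dv_g$ and satisfy \eqref{gard}.

\begin{definition}
We call $L$ \emph{obstructed} if
\begin{enumerate}
\item[(O1)] there is a smooth $v>0$ with $Lv<0$;
\item[(O2)] the only nonnegative solution $u\in H^\gamma$ of $Lu+u^p=0$ is $u=0$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{Lobs}
Let $L=P_\gamma^g$ be obstructed. Then $[g]$ contains no metric of constant $Q_\gamma$-curvature, and \eqref{flow} has no smooth solution in $[g]$ on $[0,\infty)$.
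\end{lemma}

\begin{proof}
Let $u\ge0$ in $H^\gamma$ solve $Lu=\lambda u^p$. If $\lambda\ge0$, testing with $v$ gives $u=0$. If $\lambda<0$, then $u=0$ by (O2) and scaling. This proves the first claim.

Now let $u$ be a smooth positive solution of \eqref{norm}, with $L$ in place of $P$, for all $t\ge0$. By scaling we may assume that the conserved quantity $\int u^{p+1}$ equals $1$. By H\"older's inequality,
$$q'=-\frac2p\int(Lu-qu^p)^2u^{1-p}\le-c\,\|Lu-qu^p\|^2_{(p+1)/p}.$$
By \eqref{gard}, $q$ decreases to a finite limit $q_\infty$, and $u$ is bounded in $H^\gamma$. Along a sequence of times tending to infinity, $Lu-qu^p\to0$ in $L^{(p+1)/p}$, and $u$ converges weakly to a nonnegative solution of $Lu=q_\infty u^p$. This limit is zero. So $\|u\|_2\to0$ along the sequence, and \eqref{gard} gives $q_\infty>0$. But then
$$\frac d{dt}\int u^pv=-\int u\,Lv+q\int u^pv\ge q_\infty\int u^pv .$$
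Thus $\int u^pv$ is unbounded, which contradicts $\int u^{p+1}=1$.
\end{proof}

\noindent{\sc An obstructed potential.}

\begin{proposition}\label{Pobs}
Let $d$ be the distance from a point $x_0\in\Sn$, and let $\psi=1-\alpha-\cos d$. If $\alpha>0$ is small and $\Lambda$ is large in terms of $\alpha$, then $P-\Lambda\psi_+^{p-1}$ is obstructed.
\end{proposition}

\begin{proof}
Let $B=\{\psi\le0\}$ and $v=1+\alpha-\cos d>0$. We have
$$P\psi=\lambda_0(1-\alpha-p\cos d)<Pv=\lambda_0(1+\alpha-p\cos d).$$
For small $\alpha$, both functions are negative on a neighborhood $B'$ of $B$. As in \eqref{well}, $\|\psi_-\|^2_{p+1}\ge c\,\alpha^{2-\gamma+n/2}$ and $|\la P\psi,\psi_-\ra|\le C\alpha^{1+n/2}$. By the Sobolev inequality we can therefore fix $\alpha$ so that, if $\psi_+\in H^\gamma$, then
\begin{equation}\label{trunc}
\la P\psi_+,\psi_+-\psi\ra=\|\psi_-\|^2+\la P\psi,\psi_-\ra>0 .
\end{equation}
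Outside $B'$ we have $\psi\ge2\kappa$ for some $\kappa>0$. So (O1) holds for large $\Lambda$.

Suppose that (O2) fails along a sequence $\Lambda_j\to\infty$. Dividing the solutions by $\Lambda_j^{1/(p-1)}$, we obtain nonzero $w_j\ge0$ with
$$Pw_j+\Lambda_j\big(w_j^{p-1}-\psi_+^{p-1}\big)w_j=0 .$$
Testing with $w_j-\psi$ gives
\begin{equation}\label{test}
\|w_j\|^2+\Lambda_j\int w_j\Phi(w_j)=\la P\psi,w_j\ra,
\end{equation}
where $\Phi(w)=(w^{p-1}-\psi_+^{p-1})(w-\psi)\ge0$. Hence $\|w_j\|\le\|\psi\|$. A subsequence converges weakly in $H^\gamma$ and almost everywhere to some $w$. By Fatou's lemma $w\Phi(w)=0$, so $w\in\{0,\psi_+\}$ almost everywhere. On the connected open set $\{\psi>0\}$, the function $w/\psi$ is locally in $H^1$ and takes only the values $0$ and $1$. It is therefore constant, and either $w=\psi_+$ or $w=0$.

If $w=\psi_+$, then \eqref{test} and weak lower semicontinuity give $\|\psi_+\|^2\le\la P\psi,\psi_+\ra$. This contradicts \eqref{trunc}.

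If $w=0$, then $\|w_j\|\to0$ by \eqref{test}. For large $j$ we have $P\psi-\Lambda_j\Phi(w_j)\le0$ wherever $w_j\le\kappa$. Indeed $P\psi<0$ on $B'$, and $\Phi(w_j)\ge c$ at such points outside $B'$. Thus \eqref{test} gives
$$\|w_j\|^2\le C\int_{\{w_j>\kappa\}}w_j\le C\int w_j^{p+1}\le C\|w_j\|^{p+1}.$$
This is impossible, since $0<\|w_j\|\to0$.
\end{proof}

\noindent{\sc Stability.} The obstruction survives a weak kind of convergence.

\begin{definition}\label{Dconv}
Let $L=P-V$ and $L_j=P^{g_j}_\gamma-V_j$, where $g_j$ tends uniformly to the round metric. We write $L_j\to L$ if
\begin{enumerate}
\item[(C1)] for each smooth $f$ there are smooth $f_j$ with $f_j\to f$ and $L_jf_j\to Lf$ uniformly;
\item[(C2)] $\int fL_jf\,dv_{g_j}\ge c\|f\|_{H^\gamma}^2-C\|f\|_2^2$ for all $f$, with $c,C>0$ independent of $j$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{Lstab}
If $L_j\to L$ and $L$ is obstructed, then $L_j$ is obstructed for large $j$.
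\end{lemma}

\begin{proof}
Applying (C1) to $v$ gives $v_j$ with $c\le v_j\le C$ and $L_jv_j\le-c$. This is (O1). Suppose that $L_ju_j+u_j^p=0$ with $0\le u_j\ne0$, along a subsequence. By (C2),
$$\|u_j\|^2_{H^\gamma}+\|u_j\|_{p+1}^{p+1}\le C\|u_j\|_2^2 .$$
So $u_j$ is bounded in $H^\gamma$, and $\|u_j\|_{p+1}\le C\|u_j\|_2$. By interpolation, $\|u_j\|_{p+1}\le C\|u_j\|_1$. Testing with $v_j$ gives
$$c\|u_j\|_1\le\int u_j^pv_j\,dv_{g_j}\le C\|u_j\|_1^p,$$
so that $\|u_j\|_1\ge c$. A subsequence converges weakly in $H^\gamma$ and strongly in $L^p$ to a nonzero $u\ge0$. Testing with the functions $f_j$ of (C1), we find $Lu+u^p=0$. This contradicts (O2).
\end{proof}

\section{Oscillating Poincar\'e-Einstein metrics}\label{S5}

Fix a real function $a\in C_c^\infty(\RR^n)$ and a non-integer $\sigma$ with
$$2\gamma<\sigma<\min\{n,\ 2m+2,\ 2\gamma+\tfrac12\}.$$
Let $\chi$ be a smooth function equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. For small $\eps>0$ put
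$$\delta=\eps^\gamma,\qquad r=y/\eps,\qquad z=x/\eps,\qquad\theta=z_1 .$$
We shall use repeatedly that
\begin{equation}\label{gain}
\delta\le\eps,\qquad\eps^{m+1}\le\delta,\qquad\delta^2\eps\,r^\sigma\le\eps^{1/2}y^\sigma .
\end{equation}

\noindent{\sc Profiles.}
A \emph{profile} is a smooth function $F(r,\theta,x)$, defined for $r>0$, $2\pi$-periodic in $\theta$ and supported in $x\in\supp a$, such that
$$F=\sum_{0\le j<\sigma}r^jF_j(\theta,x)+O(r^\sigma)\quad(r\le1),\qquad F=O(r^{-k})\ \text{ for all }k\quad(r\ge1).$$
The $F_j$ are smooth, and the estimates are required to persist after any number of derivatives $r\partial_r,\partial_\theta,\partial_x$. We call the sum the \emph{polynomial part} of $F$. A profile is \emph{even} if $F_j=0$ for odd $j$. We write $F=\OO(\kappa)$ if $F/\kappa$ is a profile with bounds independent of $\eps$.

Profiles are evaluated at $\theta=z_1$, $x=\eps z$, so that $\nabla_z=e_1\partial_\theta+\eps\nabla_x$. They are preserved by products, by $r\partial_r$ and $\nabla_z$, by multiplication by $r$, and by composition with smooth functions vanishing at $0$. If $F=\OO(1)$, then $(1-\chi(\eps r))F=\OO(\eps^k)$ for all $k$.

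\smallskip
\noindent{\sc The helical wave.}
Put $\varphi=\varphi_{n/2}$. Let $\Omega$ and $B$ be the rapidly decreasing solutions of
$$\Omega'=\frac{r(\varphi^2-\varphi'^2)}{n-1},\qquad B''-\frac{n-1}rB'=\frac{\Omega'}r .$$
Set $A=\Omega-(n-1)B$ and $N=\operatorname{diag}(A,B,\dots,B)$, so that $\tr N=\Omega$. The equation for $\varphi$ gives
\begin{equation}\label{Om}
\Big(\frac{\Omega'}r\Big)'=-\frac{2\varphi'^2}r,\qquad A''-\frac{n-1}rA'-\frac{\Omega'}r=-2\varphi^2 .
\end{equation}
Since $\sigma<n$, the functions $a\varphi$, $a^2\Omega$ and $a^2N$ are even profiles. Let
$$\Theta_0=\operatorname{Re}\big(e^{i\theta}(e_2+ie_3)\otimes(e_2+ie_3)\big).$$
This matrix is trace-free, commutes with $N$, and has $\tr\Theta_0^2=2$.

Suppose for a moment that $a$ is constant. Put $f=\delta a\varphi$ and $G=\exp(2f\Theta_0+2\delta^2a^2N)$, a metric in the coordinates $z$. Then $S=f'\Theta_0+\delta^2a^2N'$, and $\EE^{\rm mix}=0$. The Ricci endomorphism of a metric $dz_1^2+k(z_1)$ with constant $\det k$ is $-\partial_1\Sigma-(\tr\Sigma^2)\,e_1\otimes e_1$, where $\Sigma=\frac12k^{-1}\partial_1k$. Hence
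\begin{align*}
\Ric(G)&=e^{-2\delta^2a^2A}\Big(\tfrac14\sinh(4f)\,\Theta_0-\tfrac12\sinh^2(2f)\,e_1\otimes e_1\Big)\\
&=f\Theta_0-2f^2e_1\otimes e_1+O(\delta^3).
\end{align*}
In \eqref{ein}, the terms of order $\delta$ now vanish by the equation for $\varphi$. Those of order $\delta^2$ vanish by \eqref{Om} and the equation for $B$.

We return to variable $a$. For $\xi$ near $e_1$, choose an orthonormal pair $\nu_2(\xi),\nu_3(\xi)$ perpendicular to $\xi$, smooth in $\xi$ and equal to $e_2,e_3$ at $\xi=e_1$. Put
$$\Psi(r,\xi)=\varphi(r|\xi|)\,(\nu_2+i\nu_3)\otimes(\nu_2+i\nu_3).$$
The tensor $e^{i\xi\cdot z}\Psi$ is trace-free and divergence-free, and it solves the linearization of \eqref{ein} at $G=I$. Let $\Psi_{m+1}(r,\eta)$ be the Taylor polynomial of degree $m+1$ of $\eta\mapsto\Psi(r,e_1+\eta)$. We define
$$\Theta=\chi(\eps r)\operatorname{Re}\big(e^{i\theta}\,\Psi_{m+1}(r,-i\eps\nabla_x)\,a\big).$$
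This is a trace-free even profile, and $\Theta=a\varphi\Theta_0+\OO(\eps)$.

\smallskip
\noindent{\sc Approximate and exact solutions.}
H\"older spaces on the ball are taken with respect to $g_{\mathbb H}$.

\begin{lemma}\label{Lapp}
For small $\eps$ there is a metric $\tilde g_\eps=r^{-2}(dr^2+G_{ij}dz^idz^j)$ such that $G-I$ is an even profile vanishing for $y\ge1$, and, with $\omega=\sqrt{\det G}$,
\begin{equation}\label{G}
G=I+2\delta\Theta+\OO(\delta^2),\qquad\log\omega=\delta^2a^2\Omega+\OO(\delta^2\eps),
\end{equation}
$$\|\Ric(\tilde g_\eps)+n\tilde g_\eps\|_{\rho^\sigma C^{0,1/2}}\le C\eps^{1/2}.$$
\end{lemma}

\begin{proof}
Start with $G=\exp(2X)$, where $X=\delta\Theta+\delta^2\chi(\eps r)a^2N$. It satisfies \eqref{G}. Let $\EE_1$ and $\EE_2$ be the linear and quadratic parts of \eqref{ein} as functions of $X$. Then
$$\EE=\delta\,\EE_1(\Theta)+\delta^2\big[\EE_1(a^2N)+\EE_2(\Theta,\Theta)\big]+\OO(\delta^3).$$
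The symbol $\EE_1(\xi)$ of $\EE_1$ in the variable $z$ is a polynomial in $\xi$, and it annihilates $\Psi(\cdot,\xi)$. So the polynomial $\EE_1(e_1+\eta)\Psi_{m+1}(\cdot,\eta)$ has no terms of degree at most $m+1$. Therefore $\EE_1(\Theta)=\OO(\eps^{m+2})$. Up to $\OO(\eps)$, the bracket is the one computed with constant $a$, which is zero. By \eqref{gain}, $\EE=\OO(\delta^2\eps)$.

The profile $\EE^{\rm tan}$ is even and vanishes at $r=0$. For $1\le j\le m$, adding $\chi(r)r^{2j}G_0Y$ to $G$ leaves its coefficients of order less than $2j$ unchanged. It changes the coefficient of $r^{2j}$ by
$$j\big((2j-n)Y-(\tr Y)I\big).$$
Since $2j<n$, this map is invertible on $G_0$-symmetric endomorphisms $Y$. So $m$ successive corrections of size $\OO(\delta^2\eps)$ remove the polynomial part of $\EE^{\rm tan}$. They preserve \eqref{G} and the bound on $\EE$.

Now $G$ agrees with the Fefferman-Graham polynomial of $G_0$ up to $O(r^\sigma)$. Hence all components of $\EE$ have zero polynomial part. Thus $\EE$ and its derivatives by $r\partial_r$ and $r\nabla_z$ are bounded by $C\delta^2\eps r^\sigma$. We conclude by \eqref{gain}, because $\rho$ and $y$ are comparable on $\supp a\times(0,1]$.
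\end{proof}

Let $g_\eps$ be the metric on $\Sn$ induced by $\rho^2\tilde g_\eps$, that is, $g_\eps=J^2(G_0)_{ij}dx^idx^j$. It is smooth. By \eqref{G}, the derivatives of order $j$ of $G_0-I$ in $x$ are $O(\eps^{\gamma-j})$. So $g_\eps$ tends to the round metric in $C^\beta$ for all $\beta<\gamma$.

The linearized scalar curvature also annihilates $e^{i\xi\cdot z}\Psi$. By the argument used for $\EE_1$, the scalar curvature of $(G_0)_{ij}dz^idz^j$ is $O(\delta^2)$. That of $(G_0)_{ij}dx^idx^j$ is then $O(\eps^{2\gamma-2})$. As $G_0\to I$ in $C^1$, the conformal transformation law gives $R_{g_\eps}\to n(n-1)$ uniformly.

\begin{lemma}\label{Lex}
For small $\eps$ there is a Poincar\'e-Einstein metric $g_\eps^+=\tilde g_\eps+h$ with conformal infinity $[g_\eps]$ and $\|h\|_{\rho^\sigma C^{2,1/2}}\le C\eps^{1/2}$. Its sectional curvatures tend uniformly to $-1$ as $\eps\to0$.
\end{lemma}

\begin{proof}
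We follow \cite{GL,Bi}. Let $\beta(h)=-\operatorname{div}h+\frac12d\tr h$ be the Bianchi operator of $\tilde g_\eps$. For $g=\tilde g_\eps+h$ consider
$$\mathcal F(h)=\Ric(g)+ng+\operatorname{Sym}\nabla^g\beta(h).$$
With $g_{\mathbb H}$ in place of $\tilde g_\eps$, the derivative of $\mathcal F$ at $0$ is $\frac12(\Delta_L+2n)$, where $\Delta_L$ is the Lichnerowicz Laplacian. For $0<\sigma<n$ this is an isomorphism from $\rho^\sigma C^{2,1/2}$ onto $\rho^\sigma C^{0,1/2}$ \cite{GL,Le}. Now $\tilde g_\eps-g_{\mathbb H}=O(\delta)$ in every $C^k$. So $\mathcal F'(0)$ has a uniformly bounded inverse, and $\mathcal F''$ is uniformly bounded near $0$. By Lemma \ref{Lapp} and the contraction principle, $\mathcal F(h)=0$ has a solution with the stated bound. It is smooth in the interior.

The curvature assertion follows, and in particular $\Ric(g)<0$. The Bianchi identity gives $(\nabla^*\nabla-\Ric(g))\beta(h)=0$. Since $\beta(h)$ tends to zero at infinity, it vanishes by the maximum principle. So $g$ is Einstein. Finally, $\rho^2g$ is $C^2$ up to the boundary because $\sigma>2$.
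\end{proof}

The coordinates $(x,y)$ put $\tilde g_\eps$ in the normal form \eqref{nf}. Passing to $g^+_\eps$ changes the coefficients of the compactified metric by $O(y^\sigma)$, and their first derivatives by $O(y^{\sigma-1})$. Integrating the Hamilton equations of the normal geodesics from the boundary, one finds that the normal coordinates of $g_\eps^+$ satisfy, locally in $x$,
$$y'=y\big(1+O(y^\sigma)\big),\qquad x'=x+O(y^{1+\sigma}).$$
Since $\sigma>2\gamma$, the expansion \eqref{exp} for $g^+_\eps$ holds in the coordinates $(x,y)$, with the same coefficients.

\section{The limit operator and proof of Theorem \ref{T2}}\label{S6}

Let $P_\eps$ and $\tilde P_\eps$ be the operators on $(\Sn,g_\eps)$ defined by $g_\eps^+$ and $\tilde g_\eps$. They exist by Lemma \ref{Lbar} below.

\begin{theorem}\label{Thom}
As $\eps\to0$, we have $P_\eps\to P-c_{n,\gamma}J^{-2\gamma}a^2$ in the sense of Definition \ref{Dconv}, where
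$$c_{n,\gamma}=\frac{n-2\gamma}2\cdot\frac{\Gamma(\gamma)\,\Gamma(n-\gamma)\,\Gamma(\frac n2+1-\gamma)^2}{\Gamma(\frac n2)^2\,\Gamma(n+2-2\gamma)}>0 .$$
\end{theorem}

We prove two lemmas, and then (C1) and (C2).

\smallskip
\noindent{\sc Barriers.}
A computation gives $-\LL_{\tilde g_\eps}(y^{n-s}U)=y^{n-s}\DD U$, where
\begin{equation}\label{D}
\DD=(r\partial_r)^2-2\gamma\,r\partial_r+r^2\Delta_G+(r\partial_r\log\omega)(r\partial_r+n-s)
\end{equation}
and $\Delta_G=\omega^{-1}\partial_{z_i}\omega G^{ij}\partial_{z_j}$. Let $\DD_0$ be this operator for $G=I$. By \eqref{G} and evenness, $|\nabla_xG|\le C\eps^{\gamma-1}$ and $|r\partial_r\log\omega|\le C\delta^2r^2=C\eps^{2\gamma-2}y^2$. So, for each fixed $\nu$,
\begin{equation}\label{diff1}
\big|(\LL_{\tilde g_\eps}-\LL_{g_{\mathbb H}})(y^\nu F)\big|\le C\eps^{\gamma-1}\rho^{\nu+2}\|F\|_{C^2(\supp a\times[0,1])},
\end{equation}
where the norm is the Euclidean one in $(x,y)$. By Lemma \ref{Lex},
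\begin{equation}\label{diff2}
\big|(\LL_{g^+_\eps}-\LL_{\tilde g_\eps})u\big|\le C\eps^{1/2}\rho^\sigma\big(|\nabla u|+|\nabla^2u|\big),
\end{equation}
where the norms are hyperbolic.

\begin{lemma}\label{Lbar}
Let $g$ be $g_\eps^+$ or $\tilde g_\eps$, with $\eps$ small.
\begin{enumerate}
\item The bottom of the spectrum of $-\Delta_g$ is $n^2/4$. The Poisson extension of $f$ is bounded by $\|f\|_\infty\rho^{n-s}$.
\item Let $\tilde u$ be a $C^2$ function such that $\rho^{s-n}\tilde u$ extends continuously to the closed ball, with smooth boundary value $f$. Assume that $\tilde u$ has an expansion of the form \eqref{exp} at each $x\in\RR^n$, with last coefficient $\tilde f_*$, and that $|\LL_g\tilde u|\le\kappa\rho^{n-s+\sigma}$. Then the operator $P_g\in\{P_\eps,\tilde P_\eps\}$ of $g$ satisfies
$$|P_gf-d_\gamma J^{-s}\tilde f_*|\le C\kappa,$$
with $C$ independent of $\eps$.
\end{enumerate}
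\end{lemma}

\begin{proof}
By \eqref{rho}, \eqref{diff1} and \eqref{diff2}, for each fixed $\nu>0$,
$$-\Delta_g\rho^\nu=\nu(n-\nu)\rho^\nu+\big(\nu(\nu+1)+o(1)\big)\rho^{\nu+2}$$
uniformly as $\eps\to0$. The case $\nu=n/2$ bounds the spectrum below by $n^2/4$, which is the bottom of the essential spectrum. The case $\nu=n-s$ gives $\LL_g\rho^{n-s}>0$. So the maximum principle applies to quotients by $\rho^{n-s}$, and (1) follows.

Put $Z=C_1\rho^s-\rho^{n-s+\sigma}$. For a large fixed $C_1$ we have $\LL_gZ\ge\sigma(\sigma-2\gamma)\rho^{n-s+\sigma}$. If $u$ is the Poisson extension of $f$, then $u-\tilde u=o(\rho^{n-s})$. The maximum principle gives $|u-\tilde u|\le C\kappa Z\le C\kappa\rho^s$. Comparing the two expansions proves (2).
\end{proof}

\noindent{\sc An ordinary differential equation.}
For $\lambda\ge1$ and a continuous function $F=\sum_{0\le j<m}F_jr^{2j}+R$ on $[0,\infty)$, put
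$$|F|_\lambda=\sup|F|+\sum_{j<m}\lambda^{-2j}|F_j|+\sup_{r>0}\,(\lambda r)^{2-\sigma}|R(r)|,\qquad|F|^*_\lambda=\big|(1+r^2)^2F\big|_\lambda .$$
Since $2m-2<\sigma-2<2m$, we have
\begin{equation}\label{alg}
|F\tilde F|_\lambda\le C|F|_\lambda|\tilde F|_\lambda,\qquad|F|_\lambda\le\max\{1,\lambda'/\lambda\}^\sigma|F|_{\lambda'} .
\end{equation}

\begin{lemma}\label{Lode}
Let $k>0$, $\lambda=(1+k^2)^{1/2}$ and $|F|^*_\lambda\le1$. The problem
\begin{equation}\label{ode}
W''+\frac{1-2\gamma}rW'-k^2W=-F,\qquad W(0)=W(\infty)=0,
\end{equation}
has a unique solution. It has the form $W=\sum_{j=1}^mW_jr^{2j}+W_*r^{2\gamma}+R$, where
$$|W|\le C\lambda^{-2},\quad|W_j|\le C\lambda^{2j-2},\quad|W_*|\le C\lambda^{2\gamma-2},\quad|R|\le C\lambda^{\sigma-2}r^\sigma,$$
and $C$ is independent of $k$. In particular $|W|_\lambda\le C\lambda^{-2}$.
\end{lemma}

\begin{proof}
Uniqueness follows from the maximum principle. If $k>1$ we use $kr$ as variable. So we may assume that $k\le1$, $|F|_1\le C$, and $|F|\le C(k^2+r^{-4})$ for $r\ge1$. Since $2j(2j-2\gamma)\ne0$, subtracting a suitable $\chi(r)\sum_{j=1}^mW_jr^{2j}$ from $W$ reduces us further to the case $|F|\le Cr^{\sigma-2}$ for $r\le1$. The solution is then
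$$W(r)=\int_0^\infty\mathsf G(r,t)F(t)\,t^{1-2\gamma}dt,$$
where $\mathsf G(r,t)=(rt)^\gamma I_\gamma(k\min\{r,t\})K_\gamma(k\max\{r,t\})$. This kernel satisfies
$$0\le\mathsf G\le\frac{\min\{r,t\}^{2\gamma}}{2\gamma},\qquad k^2\int_0^\infty\mathsf G(r,t)\,t^{1-2\gamma}dt=1-\varphi_\gamma(kr)\le1 .$$
These bounds give $|W|\le C$. They also give $|W|\le Cr^{2\gamma}$, because $\sigma>2\gamma>2$ makes $|F|t^{1-2\gamma}$ integrable. Thus $(r^{1-2\gamma}W')'=O(r^{\sigma-1-2\gamma})$ on $(0,1]$. Two integrations give $W=W_*r^{2\gamma}+O(r^\sigma)$ with $|W_*|\le C$.
\end{proof}

\noindent{\sc Correctors: proof of (C1).}
Let $f\in C^\infty(\Sn)$. Its hyperbolic Poisson extension is $u_0=y^{n-s}F+y^sF_*$. Here $F$ and $F_*$ are smooth up to $y=0$, the Taylor series of $F$ in $y$ is even, $F(x,0)=f^\flat$, and $d_\gamma J^{-s}F_*(x,0)=Pf$.

We have $\LL_{\tilde g_\eps}u_0=(\LL_{\tilde g_\eps}-\LL_{g_{\mathbb H}})u_0$. By \eqref{diff1}, the contribution of $y^sF_*$ is at most $C\eps^{\gamma-1}\rho^{n-s+\sigma}$. Since $\nabla_zF=\eps\nabla_xF$, formulas \eqref{G} and \eqref{D} give
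\begin{equation}\label{err}
(\DD-\DD_0)F=\delta\eps\,r^2\operatorname{Re}(e^{i\theta}Y)+\delta^2(n-s)a^2f^\flat\,r\Omega'+\OO(\delta^2\eps).
\end{equation}
The first term is $-2\delta\eps r^2\partial_{z_i}(\Theta^{ij}\partial_{x_j}F)$, so $Y=\OO(1)$ is independent of $\theta$. All terms are even profiles. We remove them one at a time.

\emph{The oscillating term.} For an even profile $Y$ independent of $\theta$, solve \eqref{ode} with $k=1$ and source $Y$. Then subtract $d_\gamma W_*\varphi_\gamma$, which cancels the term $r^{2\gamma}$. The result $\mathcal R_0Y$ is an even profile, with bounds controlled by those of $Y$. Indeed, its decay follows from the integral formula, and the bounds on $r\partial_r$ derivatives follow from the equation. Now
$$\DD_0(e^{i\theta}W)=r^2e^{i\theta}\Big(W''+\frac{1-2\gamma}rW'-W+\mathcal AW\Big),\qquad\mathcal A=2i\eps\partial_{x_1}+\eps^2\Delta_x .$$
Put $U_1=\delta\eps\operatorname{Re}\big(e^{i\theta}\sum_{j=0}^m(\mathcal R_0\mathcal A)^j\mathcal R_0Y\big)$. Then $\DD_0U_1$ cancels the first term of \eqref{err} up to $\OO(\delta\eps^{m+2})$, and $(\DD-\DD_0)U_1=\OO(\delta^2\eps)$.

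\emph{The mean term.} Let $W^0$ be the rapidly decreasing function with
$$r^{1-2\gamma}(W^0)'=(n-s)\int_r^\infty t^{-2\gamma}\Omega'(t)\,dt ,$$
and put $U_2=\delta^2a^2f^\flat W^0$. Then $((r\partial_r)^2-2\gamma r\partial_r)U_2$ cancels the second term of \eqref{err}. Near $r=0$, the function $W^0$ is an even polynomial plus $W^0_*r^{2\gamma}+O(r^\sigma)$. The other terms of $\DD$ contain a factor $r^2$, and $2\gamma+2>\sigma$. Hence they map $U_2$ to an even profile of size $\OO(\delta^2\eps)$.

By \eqref{Om} and an integration by parts,
$$W^0_*=\frac{n-s}{2\gamma}\int_0^\infty t^{-2\gamma}\Omega'\,dt=\frac{n-s}{2\gamma(1-\gamma)}\int_0^\infty t^{1-2\gamma}\varphi'^2\,dt .$$
The integrals are finite parts, that is, analytic continuations from $\gamma<1$. We have $\varphi'=-2^{1-n/2}\Gamma(\frac n2)^{-1}t^{n/2}K_{n/2-1}$, and by \cite[6.576.4]{GR},
$$\int_0^\infty t^{\mu-1}K_\nu^2\,dt=\frac{2^{\mu-3}}{\Gamma(\mu)}\,\Gamma\Big(\frac\mu2\Big)^2\,\Gamma\Big(\frac\mu2+\nu\Big)\Gamma\Big(\frac\mu2-\nu\Big).$$
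Take $\mu=n+2-2\gamma$ and $\nu=\frac n2-1$. Using $\Gamma(2-\gamma)=-\gamma(1-\gamma)\Gamma(-\gamma)$, we find
\begin{equation}\label{const}
d_\gamma W^0_*=-c_{n,\gamma}.
\end{equation}

\emph{The remainder.} At this point $(\DD-\DD_0)F+\DD\big(\chi(y)(U_1+U_2)\big)$ is an even profile of size $\OO(\delta^2\eps)$ which vanishes at $r=0$. The leading term of $\DD(r^{2j}Y)$ is $2j(2j-2\gamma)r^{2j}Y$. So we can remove the polynomial part by adding a function $U_3=\chi(r)\sum_{j=1}^mr^{2j}Y_j(\theta,x)=\OO(\delta^2\eps)$. The remaining error is at most $C\delta^2\eps r^\sigma$.

Set
$$\tilde u=u_0+y^{n-s}\big(\chi(y)(U_1+U_2)+U_3\big).$$
The boundary value $f_\eps$ of $\rho^{s-n}\tilde u$ is smooth, and $f_\eps=f+O(\delta\eps)$. The first and second hyperbolic derivatives of $\tilde u$ are bounded by $C\rho^{n-s}$. So \eqref{gain} and \eqref{diff2} give $|\LL_{g_\eps^+}\tilde u|\le o(1)\rho^{n-s+\sigma}$. Since $\delta^2r^{2\gamma}=y^{2\gamma}$, the coefficient of $y^s$ in $\tilde u$ is $F_*(x,0)+W^0_*a^2f^\flat$. Lemma \ref{Lbar} and \eqref{const} now give
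$$P_\eps f_\eps=Pf-c_{n,\gamma}J^{-2\gamma}a^2f+o(1)$$
uniformly on $\Sn$. This proves (C1).

\smallskip
\noindent{\sc Uniform coercivity: proof of (C2).}
It suffices to consider smooth $f$.

\emph{Step 1: reduction to $\tilde P_\eps$.} Let $\tilde u$ be the Poisson extension of $f$ for $\tilde g_\eps$. By Lemma \ref{Lbar}(1), interior Schauder estimates and \eqref{diff2},
$$|\LL_{g^+_\eps}\tilde u|\le C\|f\|_\infty\rho^{n-s+\sigma}.$$
By Lemma \ref{Lbar}(2), $P_\eps-\tilde P_\eps$ is uniformly bounded for the $L^\infty$ norm. It is symmetric with respect to $dv_{g_\eps}$. So it is uniformly bounded on $L^1$, and on $L^2$ by interpolation. It is therefore enough to show that the symmetric form
$$\mathcal B(f,\tilde f)=\int\tilde f\,\tilde P_\eps f\,dv_{g_\eps}-\la Pf,\tilde f\ra$$
satisfies
\begin{equation}\label{goal}
|\mathcal B(f,f)|\le o(1)\|f\|^2_{H^\gamma}+C\|f\|_{H^\gamma}\|f\|_2 .
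\end{equation}

\emph{Step 2: localization.} Fix $\zeta\in C_c^\infty(\RR^n)$ equal to $1$ near $\supp a$. Write $f'=\zeta f$ and $f''=f-f'$. By the formula for the Poisson kernel, the hyperbolic extension of $f''$ equals $y^sF$ on $\supp a\times[0,1]$, with $\|F\|_{C^2}\le C\|f\|_2$. In particular $|Pf''|\le C\|f\|_2$ on $\supp a$, which is the only place where the two volume forms differ. By \eqref{diff1} and Lemma \ref{Lbar}(2), we also have $\|(\tilde P_\eps-P)f''\|_\infty\le C\|f\|_2$. Hence
$$|\mathcal B(f,f)-\mathcal B(f',f')|=|\mathcal B(f'',f+f')|\le C\|f\|_2^2 .$$
So we may assume that $f$ is supported in a fixed compact subset of $\RR^n$.

\emph{Step 3: a Neumann series.} With $W=\omega^{1/2}U$, the equation $\DD U=0$ becomes
\begin{equation}\label{W}
W''+\frac{1-2\gamma}rW'+\Delta_zW=-\mathcal KW,\qquad\mathcal K=\partial_{z_i}b^{ij}\partial_{z_j}+b^0 .
\end{equation}
Here $b^{ij}$ are the entries of $G^{-1}-I$, and
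$$b^0=\frac{n-s}r(\log\omega)'-\omega^{-1/2}\Big(\partial_r^2+\frac{1-2\gamma}r\partial_r+\partial_{z_i}G^{ij}\partial_{z_j}\Big)\omega^{1/2}.$$
By \eqref{G}, $b^{ij}=-2\delta\Theta^{ij}+\OO(\delta^2)$, and $r^2b^0=\OO(\delta^2)$ is an even profile vanishing at $r=0$.

Let a hat denote the Fourier transform in $z$, and let $\la\xi\ra=(1+|\xi|^2)^{1/2}$. For $\mu\in\RR$, let $\mathcal X_\mu$ and $\mathcal Y_\mu$ be the spaces with norms
$$\big\|\la\xi\ra^\mu\,|\hat W(\cdot,\xi)|_{\la\xi\ra}\big\|_{L^2(d\xi)}\qquad\text{and}\qquad\big\|\la\xi\ra^\mu\,|\hat W(\cdot,\xi)|^*_{\la\xi\ra}\big\|_{L^2(d\xi)} .$$
The flat extension $\Pi$, given by the multiplier $\varphi_\gamma(r|\xi|)$, is bounded from $H^\mu$ to $\mathcal X_\mu$. Apply Lemma \ref{Lode} with $k=|\xi|$. It shows that the solution operator $\mathcal R$ of \eqref{ode} is bounded from $\mathcal Y_{\mu-2}$ to $\mathcal X_\mu$. It also shows that the map $\mathcal T:F\mapsto W_*$ is bounded from $\mathcal Y_{\mu-2}$ to $H^{\mu-2\gamma}$.

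By \eqref{alg} and the inequalities of Peetre and Young, $\mathcal K$ maps $\mathcal X_\mu$ to $\mathcal Y_{\mu-2}$. Its norm is at most a constant times the sum, over the coefficients $b$, of
$$[b]=\int\la\xi\ra^{|\mu|+\sigma+2}\,|\hat b(\cdot,\xi)|_1^*\,d\xi .$$
If $b=\sum_le^{il\theta}b_l(r,x)$, then $\hat b=\sum_l\eps^{-n}\tilde b_l\big(r,(\xi-le_1)/\eps\big)$, where $\tilde b_l$ is the Fourier transform in $x$. So $[b]$ is controlled by the profile bounds, uniformly in $\eps$. Only $l=\pm1$ occur in $\Theta$. Hence the part of $\Theta$ with frequencies $|\xi|<\frac12$ has $[\,\cdot\,]=O(\eps^k)$ for all $k$. We can therefore write
$$\mathcal K=\mathcal K_1+\mathcal K_2,\qquad\|\mathcal K_1\|\le C\delta,\qquad\|\mathcal K_2\|\le C\delta^2,$$
where the coefficients of $\mathcal K_1$ contain only frequencies $|\xi|\ge\frac12$.

Put $\omega_0=\omega|_{r=0}$ and $\phi=\omega_0^{1/2}f^\flat$. For fixed $\mu$ and small $\eps$, the series
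$$W=\sum_{j\ge0}(\mathcal R\mathcal K)^j\Pi\phi$$
converges in $\mathcal X_\mu$ and solves \eqref{W}. Take first $\mu>\sigma+n/2$. Then the bounds of Lemma \ref{Lode} are integrable in $\xi$. So $W$ is continuous up to $r=0$, and it tends to zero at infinity by dominated convergence and the Riemann-Lebesgue lemma. Moreover, $d_\gamma$ times its coefficient of $r^{2\gamma}$ equals
$$(-\Delta_z)^\gamma\phi+E\phi,\qquad E=d_\gamma\mathcal T\mathcal K\sum_{j\ge0}(\mathcal R\mathcal K)^j\Pi .$$

The function $y^{n-s}\omega^{-1/2}W$ is the Poisson extension of $f$ for $\tilde g_\eps$. Indeed, $y^{n-s}+\rho^{n-s}$ is a strict supersolution by \eqref{rho} and \eqref{diff1}. The difference of the two solutions, divided by this supersolution, vanishes at $y=0$ and at infinity, and so it is zero. Since $\omega$ is even up to $O(r^\sigma)$, we conclude that
\begin{equation}\label{form}
\int f\tilde P_\eps f\,dv_{g_\eps}=\int_{\RR^n}\phi\,(-\Delta_x)^\gamma\phi\,dx+\delta^{-2}\int_{\RR^n}\phi\,E\phi\,dx .
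\end{equation}

\emph{Step 4: the estimate.} Now take $\mu=\gamma$, and let $E_1=d_\gamma\mathcal T\mathcal K_1\Pi$. As operators from $H^\gamma$ to $H^{-\gamma}$ in the variable $z$, we have $\|E_1\|\le C\delta$ and $\|E-E_1\|\le C\delta^2$. Let $\phi_0$ be the part of $\phi$ with frequencies $|\xi|<\frac14$. Since $\Pi$ and $\mathcal T$ preserve frequencies, $\la E_1\phi_0,\phi_0\ra=0$. Also $\|\phi-\phi_0\|_{H^\gamma}\le C\|(-\Delta_z)^{\gamma/2}\phi\|_2$. Thus, in the variable $z$,
$$|\la E\phi,\phi\ra|\le C\delta\,\|(-\Delta_z)^{\gamma/2}\phi\|_2\,\|\phi\|_{H^\gamma}+C\delta^2\|\phi\|^2_{H^\gamma}.$$
We return to the variable $x$, using $(-\Delta_z)^{\gamma/2}=\delta(-\Delta_x)^{\gamma/2}$. The last term of \eqref{form} is then bounded by
$$C\delta\|\phi\|^2_{H^\gamma}+C\|\phi\|_{H^\gamma}\|\phi\|_2 .$$
Finally, $\omega_0-1=O(\eps^{2\gamma-m-1})$ in $C^{m+1}(\RR^n)$, and $2\gamma>m+1$. So $\|\phi-f^\flat\|_{H^\gamma}\le o(1)\|f\|_{H^\gamma}$, and the first term on the right of \eqref{form} is $\la Pf,f\ra+o(1)\|f\|^2_{H^\gamma}$. This proves \eqref{goal}, and with it Theorem \ref{Thom}. \qed

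\subsection*{Proof of Theorem \ref{T2}}
Let $V=\Lambda\psi_+^{p-1}$ be given by Proposition \ref{Pobs}, with $x_0$ the point at infinity of $\RR^n$. It is continuous and nonnegative, and has compact support in $\RR^n$. Since $c_{n,\gamma}>0$, it is a uniform limit of functions $c_{n,\gamma}J^{-2\gamma}a^2$ with $a\in C_c^\infty(\RR^n)$. Uniform convergence of potentials implies (C1) and (C2). So by Lemma \ref{Lstab} we can fix $a$ such that $P-c_{n,\gamma}J^{-2\gamma}a^2$ is obstructed.

Let $g_\eps^+$ be the Poincar\'e-Einstein metrics built from this $a$. By Theorem \ref{Thom} and Lemma \ref{Lstab}, the operator $P_\eps$ is obstructed for all small $\eps$. Take a sequence $\eps_j\to0$. Assertions (a) and (b) follow from Lemma \ref{Lobs}. Assertion (c) holds for the metric $v^{4/(n-2\gamma)}g_{\eps_j}$, with $v$ given by (O1). Assertion (d) was proved in Section \ref{S5} and in Lemma \ref{Lbar}(1). \qed

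\end{document}
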